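\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ip}{\tfrac{i\pi}{2}}

\title{Completeness of the Nonlinear Integral Equation\\ for Repulsive Sine-Gordon Theory in Finite Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the counting problem for the nonlinear integral equation (NLIE) of sine-Gordon and massive Thirring theory, defined by the scaling limit of the light-cone lattice along a subsequence of lattice sizes. For every repulsive coupling and every topological charge, we prove that the spectrum is discrete at all volumes and that its ultraviolet limit is exactly the $c=1$ spectrum, multiplicities included. We also prove that every level, at every volume, is given by a solution of the NLIE with finitely many sources. For irrational $\beta^2/\pi$ this solution obeys the quantisation rule of Feverati, Ravanini and Tak\'acs, including its conjectured extension to odd charge. For rational $\beta^2/\pi$ the same holds if sources at infinity are admitted.
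\end{abstract}

\section{Introduction}

The energy levels of a two-dimensional field theory on a circle connect its ultraviolet operator content to its particle spectrum. They can be approximated by truncating the conformal space of states \cite{YZ}. In integrable theories they can also be computed from the thermodynamic Bethe Ansatz and its continuation to excited states \cite{TBA}.

For sine-Gordon/massive Thirring (sG/mTh) theory the most economical tool is the NLIE \cite{KBP,DdV95}, which comes from the light-cone lattice \cite{DdV87}. Excited states were brought into it in \cite{FMQR,DdV97}. Feverati, Ravanini and Tak\'acs \cite{FRT} corrected the equation and found the quantisation rule that selects sG/mTh states. They supported the rule with ultraviolet calculations and numerical comparisons, and conjectured a version for odd topological charge in \cite{FRTodd}.

These works start from a chosen configuration of sources and compute its energy. This does not show that every state is reached, or that each conformal level appears with the right multiplicity. The question was posed in \cite{FRT} as the \emph{counting problem}, and again in \cite{Rav}. It is difficult because the arrangement of complex roots and special objects changes with the volume and the coupling.

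The closest rigorous results known to us concern massless models. Kozlowski \cite{Koz} controls the XXZ states that have real Bethe roots. Conti and Masoero \cite{CM} classify the real-root solutions of the conformal NLIE at large momentum in the attractive regime. Masoero and Ruzza \cite{MR} classify the solutions of the conformal Bethe equations at the free fermion point. The Gaussian limit of the six-vertex height function is proved for a range of anisotropies in \cite{DKLM}.

In this paper we solve the counting problem for the massive theory in the repulsive regime $4\pi<\beta^2<8\pi$. As in \cite{FRT}, the starting point is the light-cone lattice, and by sG/mTh theory we mean its scaling limit. Nothing is assumed about the Bethe roots. The basic input is that the spin-$\frac12$ and spin-$1$ Lax operators are both unitary in this regime, which bounds all transfer matrix eigenvalues at once.

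Section 2 states the result. Section 3 gives the bounds, and section 4 uses them to limit the number of sources and to quantise the kink energies. In section 5 we count the states, and in section 6 we take the continuum limit of the NLIE.

\section{The sine-Gordon/massive Thirring model and the NLIE}

\subsection{$c=1$ CFT}

We use the parameters of \cite{FRT}:
\[
\gamma=\frac{\pi}{p+1},\qquad \beta^2=8(\pi-\gamma),\qquad R^2=\frac{p+1}{2p},\qquad l=\mathcal ML .
\]
Here $\mathcal M$ is the soliton mass, $L$ is the circumference, and $p>1$. A state of energy $E$ (bulk term subtracted) and momentum $P$ is recorded by $\cE^\pm=L(E\pm P)/2$.

The vertex operator $V_{(n,m)}$ has weights $\Delta^\pm_{n,m}=\frac12(n/R\pm mR/2)^2$. Fix an integer topological charge $m\ge0$ and $\sigma\in\{0,1\}$; negative charges follow by charge conjugation. Let $\Sigma_{CFT}$ be the multiset of pairs
\[
\cE^\pm=2\pi\left(\Delta^\pm_{n,m}+|\lambda_\pm|-\tfrac1{24}\right),\qquad n\in\ZZ+\tfrac\sigma2,
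\]
where $\lambda_+$ and $\lambda_-$ run over all partitions. Sine-Gordon theory has $\sigma=0$, and the Thirring model has $\sigma\equiv m \bmod 2$ \cite{KM}. We shall use the function
\begin{equation}\label{e}
e(\vartheta)=\frac{\vartheta^2}{2(\pi-\gamma)}-\frac\pi{12},\qquad
e\Big(2(\pi-\gamma)n\pm\frac{\pi m}2\Big)=2\pi\Big(\Delta^\pm_{n,m}-\frac1{24}\Big).
\end{equation}

\subsection{Nonlinear integral equation}

Put $s(\theta)=\sinh(\gamma\theta/\pi)$. Rapidities live on the cylinder $\mathbb C/i\pi(p+1)\ZZ$. A nonreal root $v$ is \emph{close} if $|\Im v|<\pi$ and \emph{wide} if $\pi<\Im v<\pi p$. Define
\[
\varphi(\theta)=2\gamma+i\log\frac{s(\theta+i\pi)}{s(\theta-i\pi)},
\]
taken continuous along horizontal lines and zero at $\Re\theta=+\infty$. Then
\begin{equation}\label{refl}
\varphi(\theta)+\varphi(-\theta)=\varphi(\theta-\infty)=
\begin{cases}4\gamma-2\pi,&|\Im\theta|<\pi,\\ 4\gamma,&\pi<\Im\theta<\pi p.\end{cases}
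\end{equation}
On the real line the kernel $B=\varphi'/2\pi$ has $\|B\|_1=1-2\gamma/\pi<1$. Set
\[
G=(1+B*)^{-1}B,\qquad \chi_v=(1+B*)^{-1}\varphi(\cdot-v)+\mathrm{const},
\]
with the constant chosen so that $\chi_v$ has opposite limits at $\pm\infty$. For real or close $v$, $\chi_v$ is the soliton phase shift $\chi(\cdot-v)$, and its limit at $+\infty$ is $\chi_\infty=\pi(p-1)/2p$. For wide $v$ it is the second determination, with limit $2\chi_\infty-\pi$. This agrees with the convention of \cite{FRT} for self-conjugate roots.

The \emph{sources} are finitely many real points $h$ with integer weights $n_h$, together with a finite conjugation invariant family of $M_C$ close and $M_W$ wide roots. We give them the \emph{charges} $n_h$, $-1$ and $-2$ respectively. The NLIE and its energies are
\begin{align}
Z(x)&=l\sinh x+\pi\delta+\sum_hn_h\chi_h(x)-\sum_{v\ \mathrm{complex}}\chi_v(x)+G*\cQ(x),\label{nlie}\\
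\cE^\pm&=\frac l2\Big[\sum_hn_he^{\pm h}-\sum_{v\ \mathrm{close}}e^{\pm v}\mp\int\frac{dx}{2\pi}e^{\pm x}\cQ(x)\Big].\label{energy}
\end{align}
Here $\delta\in\{0,1\}$, and $\cQ\in(-\pi,\pi)$ is $Z$ reduced modulo $2\pi$. The oscillatory integral is defined with a smooth cutoff, or equivalently by shifting the contour. Our $Z$ is that of \cite{FRT} plus $\pi\delta$. A root may lie on the edge of its strip; then $\chi_v$ is a boundary value and (\ref{nlie}) holds outside a finite set.

A \emph{solution} must also obey the quantisation conditions. We state them in a form that covers coincident roots.
\begin{enumerate}
\item The measure $\frac1{2\pi}d(Z-\cQ)-\sum n_h\delta_h$ is a sum of unit point masses. These are the real roots.
\item The function $a=e^{iZ}$ is meromorphic on the cylinder, with the zeros and poles of $Q(\theta+i\pi)/Q(\theta-i\pi)$, and $(1+a(\theta))Q(\theta-i\pi)/Q(\theta)$ is holomorphic. Here $Q$ is any holomorphic function whose zeros are the real and complex roots.
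\end{enumerate}
At a simple root $v$ with no root at $v\pm i\pi$, the second condition reads $e^{iZ(v)}=-1$. Normal holes, special holes and special roots have $n_h=1$, $-1$ and $-2$.

\subsection{The light-cone lattice and the main result}

For a chain of spins with real inhomogeneities $\xi_j$ and twist $\alpha$, the commuting transfer matrices are
\begin{gather*}
\hat\tau(\theta)=\mathrm{tr}_0\,e^{i\alpha\sigma_0^z}\prod_j\mathsf L_{0j}(\theta-\xi_j),\\
\mathsf L_{0j}(\theta)=\frac{s(\theta+\ip\sigma^z_0\sigma^z_j)+i\sin\gamma\,(\sigma_0^+\sigma_j^-+\sigma_0^-\sigma_j^+)}{\kappa(\theta)},\qquad
\log\kappa(\theta)=\int\frac{\log|s(x+i\pi)|^2}{2\pi\cosh(\theta-x)}dx .
\end{gather*}
The factor $\kappa$ removes the bulk energy. It is holomorphic and nonzero for $|\Im\theta|<3\pi/2$, and $\kappa(\theta+\ip)\kappa(\theta-\ip)=s(\theta+i\pi)s(\theta-i\pi)$. The eigenvalues $\tau(\theta)$ do not depend on the order of the sites. We write $S$ for the third component of the total spin.

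The \emph{light-cone chain} has $N$ sites at each of the two \emph{centres} $\xi=\pm\Theta$, where $\Theta=\log(4N/l)$. We also need the \emph{homogeneous chain}, which has $N$ sites at the single centre $\xi=0$. At each centre define
\begin{equation}\label{A}
-N\log|\tau(\xi+x)|=A^+_\xi e^{x}+A^-_\xi e^{-x}+O(x^2),\qquad \cH_\xi=A^+_\xi+A^-_\xi .
\end{equation}
We call $\cH=\sum_\xi\cH_\xi$ the \emph{height} of the state; it is infinite if some $\tau(\xi)$ vanishes. For the light-cone chain put
\[
\cE^\pm=A^\mp_{\pm\Theta},\qquad \cF^\pm=A^\pm_{\pm\Theta},
\]
and for the homogeneous chain put $\cF^\pm=A^\pm_0$.

Lemma \ref{window} will explain these numbers. At bounded height, $\cH$ is the rescaled local Hamiltonian up to $o(1)$. The light-cone translations $\tau(\pm\Theta+\ip)$ equal $\exp[\pm i(\cE^\pm-\cF^\pm+o(1))/N]$ up to sign. The terms $\cF^\pm$ come from rapidities beyond the cutoff $\Theta$. They are the energies of the massless doublers that accompany the massive theory on this lattice \cite{RS,DS}. The physical states are those in which the doublers are not excited.

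Given $m$ and $\sigma$, choose an integer $S\ge0$, the twist and the parity of $N$ so that
\begin{equation}\label{choice}
\omega:=\frac{\pi m}2-(\pi-\gamma)S\in\Big(-\frac\pi2,\frac\pi2\Big),\qquad \alpha=\frac{\pi m}2,\qquad N\equiv S+\sigma \bmod 2 .
\end{equation}
For even $m$ the chain is periodic. Let $\Sigma_N(l)$ be the multiset of points $(\cE^+,\cE^-,\cF^+,\cF^-)$ over the eigenstates of spin $S$ and finite height. Convergence of multisets means convergence of their counting measures against continuous functions of compact support.

\begin{theorem}
Let $p>1$, $m\ge0$ and $\sigma\in\{0,1\}$. Every sequence $N\to\infty$ obeying (\ref{choice}) has a subsequence along which $\Sigma_N(l)$ converges for all $l>0$. In the limit $\cF^\pm\ge e(\omega)$. Let the physical spectrum $\Sigma(l)$ be the multiset of pairs $(\cE^+,\cE^-)$ at the limit points with $\cF^+=\cF^-=e(\omega)$.
\begin{enumerate}
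\item[(a)] $\Sigma(l)$ has finitely many points below any energy. Its energies, listed in increasing order, are locally Lipschitz on $0<l<\infty$. As $l\to0$, $\Sigma(l)$ converges to $\Sigma_{CFT}$ with multiplicities. For $0<\mathsf q,\bar{\mathsf q}<1$, with $\eta$ the Dedekind function,
\[
\lim_{l\to0}\sum_{\Sigma(l)}\mathsf q^{\cE^+/2\pi}\,\bar{\mathsf q}^{\cE^-/2\pi}
=\frac1{\eta(\mathsf q)\eta(\bar{\mathsf q})}\sum_{n\in\ZZ+\sigma/2}\mathsf q^{\Delta^+_{n,m}}\,\bar{\mathsf q}^{\Delta^-_{n,m}} .
\]
\item[(b)] If $p$ is irrational, then for every $l>0$ each point of $\Sigma(l)$ is given by (\ref{energy}) for a solution of (\ref{nlie}) with
\begin{equation}\label{rule}
\sum n_h-M_C-2M_W=m,\qquad \delta+M_W\equiv m+\sigma \bmod 2 .
\end{equation}
\item[(c)] If $p$ is rational, the same holds with charges $m^\pm\le0$ allowed at $\pm\infty$, where $R^2m^\pm(m^\pm-m)\in\ZZ$. That is, $\chi_\infty(m^--m^+)$ is added to the right side of (\ref{nlie}), and the finite sources have total charge $m-m^+-m^-$.
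\end{enumerate}
\end{theorem}

The number of self-conjugate roots has the parity of $M_W$. So (\ref{rule}) is the rule of \cite{FRT} for even $m$, and it gives both rules conjectured in \cite{FRTodd} for odd $m$.

In the proofs, $C$ and $c$ are positive constants independent of $N$ and of the state. They are uniform for $\gamma$ in compact subsets of $(0,\pi/2]$. We pass to subsequences freely. The \emph{strip} is $|\Im\theta|\le\pi/2$.

\section{Bounds on the transfer matrix}

\subsection{Unitarity}

Let $\mathsf S^z=\mathrm{diag}(1,0,-1)$ and $\mathsf S^+=\sqrt{2\cos\gamma}\,(e_{12}+e_{23})=(\mathsf S^-)^T$. The fusion relation \cite{KR} is
\begin{gather}
\hat\tau(\theta+\ip)\hat\tau(\theta-\ip)=1+\hat y(\theta),\qquad
\hat y(\theta)=\mathrm{tr}_0\,e^{2i\alpha\mathsf S^z}\prod_j\mathsf L^{(1)}_{0j}(\theta-\xi_j),\label{fusion}\\
\mathsf L^{(1)}_{0j}(\theta)=\frac{s(\theta)}{s(\theta+i\pi)s(\theta-i\pi)}
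\Big[s(\theta+i\pi\mathsf S^z\sigma_j^z)+i\sin\gamma\,(\mathsf S^+\sigma_j^-+\mathsf S^-\sigma_j^+)\Big].\nonumber
\end{gather}

\begin{lemma}\label{unit}
Take any set of sites and let $\theta$ lie in the strip. The entries of $\prod\mathsf L_{0j}$, viewed as a matrix in the space $0$, have norm at most $1$. Those of $\prod\mathsf L^{(1)}_{0j}$ have norm at most $\prod|\tanh\frac{\theta-\xi_j}2|$. For real twist, $\hat\tau(\theta)^*=\hat\tau(\bar\theta)$.
\end{lemma}

\begin{proof}
Both Lax operators are unitary at $\theta=x+\ip$ with $x$ real. For $\mathsf L$ this follows from $|s(x+i\pi)|^2=s(x)^2+\sin^2\gamma$. The bracket in $\mathsf L^{(1)}$ splits into scalars $s(x+\frac{3i\pi}2)$ and $2\times2$ blocks. Each block has diagonal entries $s(x\pm\ip)$ and off-diagonal entries $i\sin\gamma\sqrt{2\cos\gamma}$, which are imaginary because $\gamma\le\pi/2$. Unitarity follows from $|s(x+\frac{3i\pi}2)|^2=|s(x+\ip)|^2+\sin\gamma\sin2\gamma$.

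Taking the adjoint of every entry amounts to replacing $\theta$ by $\bar\theta$ and conjugating by a signed permutation in the space $0$. This gives the last assertion, and it bounds the entries by $1$ on the lower edge of the strip too. The entries are bounded and holomorphic in the strip, and $\mathsf L^{(1)}(0)=0$. Since $|\tanh\frac\theta2|=1$ on both edges, the maximum principle completes the proof.
\end{proof}

Put $\rho_\xi(x)=N/\cosh(x-\xi)$ and $\rho=\sum_\xi\rho_\xi$. In the strip
\begin{equation}\label{tanh}
-\log\Big|\tanh\frac{x+iv}2\Big|=\mathrm{artanh}\frac{\cos v}{\cosh x}\ge\frac{\cos v}{\cosh x}.
\end{equation}
Hence every eigenvalue satisfies
\begin{equation}\label{ybound}
|y(x+iv)|\le9e^{-\rho(x)\cos v}.
\end{equation}
This remains true if each $\xi_j$ is moved by at most $1/2N$.

\subsection{Eigenvalues of bounded height}

For real $x$ we have $1+y(x)=|\tau(x+\ip)|^2$. The function $t(\theta)=\tau(\theta)\prod_j\kappa(\theta-\xi_j)$ is a nonzero Laurent polynomial in $e^{\gamma\theta/\pi}$. The Poisson--Jensen formula for the strip therefore gives
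\begin{equation}\label{PJ}
\tau(\theta)=\pm\prod_z\tanh\frac{\theta-z}2\ \exp\int\frac{\log(1+y(x))}{2\pi\cosh(\theta-x)}dx .
\end{equation}
Here $z$ runs over the zeros of $\tau$ inside the strip, which form a conjugation invariant set. Representations of this kind are standard in the functional relation method \cite{KP,BH}.

The rescaled local Hamiltonian is $\cK=\sum_\xi\cK_\xi$, with $\cK_\xi=iN(\log\tau)'(\xi+\ip)$. We compare it and the height with the positive quantity
\[
\Xi_\xi=\sum_z\rho_\xi(\Re z)\cos\Im z+\int\rho_\xi(x)\,|\log(1+y(x))|\frac{dx}{2\pi}.
\]

\begin{lemma}\label{window}
For $N\ge2$, both $\cH_\xi$ and $\cK_\xi$ are at least $\Xi_\xi-C$, with an absolute constant $C$. Suppose $\Xi_\xi\le K$, where $1\le K\le cN$. Then $\tau$ has no zeros and $|\log(\pm\tau)|\le1/10$ on a \emph{window} $|\Re\theta-\xi|\le d$ of the strip, where $d=\log(N/K)-C$. For $\theta$ in the strip with $|\Re\theta|\le1$,
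\begin{gather}
N\log(\pm\tau(\xi+\theta))=-A^+_\xi e^\theta-A^-_\xi e^{-\theta}+O(K^3/N^2),\label{expand}\\
A^\pm_\xi=2N\Big[\sum_{\pm(\Re z-\xi)>0}e^{\mp(z-\xi)}-\int_{\pm(x-\xi)>0}e^{\mp(x-\xi)}\log(1+y)\frac{dx}{2\pi}\Big]+O(K^3/N^2).\label{Asum}
\end{gather}
For bounded $K$ we have $\cK_\xi=\cH_\xi+o(1)$ and $A^\pm_\xi\ge-9/2\pi-o(1)$.
\end{lemma}

\begin{proof}
Shift $\xi$ to $0$. The bound on $\cH_\xi$ follows from (\ref{tanh})--(\ref{PJ}) and $\int\rho_\xi e^{-\rho_\xi}dx\le C$. Differentiating (\ref{PJ}) gives
\[
\cK_\xi=\sum_z\frac N{\cosh z}-N\int\frac{\cosh x}{\sinh^2x}\log(1+y)\frac{dx}{2\pi}.
\]
Here $\Re(1/\cosh z)\ge\cos\Im z/\cosh\Re z$. The positive part of the logarithm is at most $9|\tanh\frac x2|^N$ and contributes $O(1)$. This gives the bound on $\cK_\xi$.

At a zero with $0\le\Im z\le\pi/2$ we have $y(z-\ip)=-1$, so $\rho_\xi(\Re z)\sin\Im z\le\log9$. Also $\rho_\xi(\Re z)\cos\Im z\le K$. Thus $\rho_\xi(\Re z)\le CK$, and we can choose $d$ so that all zeros are at distance at least $2$ from the window.

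For $\theta$ in the window, expand $\log(\pm\tanh\frac{\theta-z}2)$ in odd powers of $e^{\mp(\theta-z)}$ and pair conjugate zeros. Use $|\cos kv|\le k\cos v$ for odd $k$, and $e^{-|x-x'|}\le\rho_\xi(x')/\rho_\xi(x)$. The zeros, and the integral over $|x-\Re\theta|>1$, then contribute $O(K/\rho_\xi(\Re\theta))$. In the rest of the integral, (\ref{ybound}) lets us move the contour away from the pole of the kernel, and the contribution is $O(e^{-c\rho_\xi(\Re\theta)})$. This proves the bound on the window.

Near the centre we keep the first term of each expansion. The remainder, multiplied by $N$, is $O(K^3/N^2)$ together with its derivative. This gives (\ref{expand}), (\ref{Asum}) and $\cK_\xi=\cH_\xi+o(1)$. Finally, the sum in (\ref{Asum}) is nonnegative, and $\int_0^\infty2Ne^{-x}\,9e^{-\rho_\xi}dx\to9$.
\end{proof}

We shall use the following fact twice. Let $F$ be holomorphic and $O(1)$ on the window, with $F(x+\ip)+F(x-\ip)=O(e^{-\rho_\xi(x)/2})$. Integrating $F(\theta')/\sinh(\theta'-\theta)$ around the window gives
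\begin{equation}\label{cauchy}
F(\theta)=O(e^{-d}+N^{-1})=O(K/N)\qquad\text{for }|\theta-\xi|\le1 .
\end{equation}

\subsection{Dependence on the volume and the twist}

For real $x$ the matrices $\hat\tau(x)$ are Hermitian and commute. By Rellich's theorem \cite{Kato}, they have a common orthonormal eigenbasis that is analytic in $\Theta$ at fixed $\alpha$, or in $\alpha$ at fixed $\Theta$. We call such a branch a \emph{level}.

\begin{lemma}\label{lip}
Let $K=1+\max(\cH,0)\le cN$. Along a level, $|\partial_\Theta A^\pm_\xi|\le CK$, and likewise $|\partial_\alpha A^\pm_\xi|\le CK$.
\end{lemma}

\begin{proof}
Let a dot denote the derivative at fixed $\theta-\xi$. The derivative of an eigenvalue is the expectation value of the derivative of the operator. Group the sites by centres, so that only the product belonging to the other centre depends on $\Theta$. Lemma \ref{unit} and Cauchy's estimate give
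\[
|\dot\tau(\theta)|\le\frac C{\pi/2-|\Im\theta|},\qquad |\dot y(\theta)|\le Ce^{-\rho_\xi(\Re\theta)/2}\quad\text{for }|\Im\theta|\le\frac\pi4 .
\]
The same bounds hold for the derivative in $\alpha$.

Put $F=\dot\tau/\tau$. Then $F(\theta+\ip)+F(\theta-\ip)=\dot y/(1+y)$. This continues $F$ across the horizontal edges of the window, with $|F|\le C/\big||\Im\theta|-\frac\pi2\big|$ on both sides. The function $|F|^{1/2}$ is subharmonic and has a locally integrable majorant. Hence $F=O(1)$ on the window, after reducing $d$ by $1$. Now (\ref{cauchy}) and (\ref{A}) give the claim.
\end{proof}

By Gronwall's inequality, a sequence of levels whose height is bounded at one point has bounded height on compact ranges of $\log l$ and $\alpha$.

\section{Sources and kink energies}

In this section we consider a sequence of eigenstates of either chain, with $N\to\infty$, bounded height and $l$ bounded above. The parameters $\gamma$, $\alpha$ and $l$ may depend on $N$. Spin reversal sends $(\alpha,S)$ to $(-\alpha,-S)$, so we may assume $S\ge0$.

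\subsection{The counting function}

Tarasov and Varchenko \cite[section 4]{TV} proved that the Bethe vectors form a basis of each spin sector for generic $\gamma$, $\xi_j$ and $\alpha$. With $W(\theta)=\prod_js(\theta-\xi_j)$, every eigenvalue then satisfies
\begin{equation}\label{TQ}
t(\theta)Q(\theta)=e^{i\alpha}W(\theta+\ip)Q(\theta-i\pi)+e^{-i\alpha}W(\theta-\ip)Q(\theta+i\pi),
\end{equation}
where $Q(\theta)=\prod_{k=1}^Ms(\theta-v_k)$ and $M+S$ is half the number of sites. The roots are distinct, none equals $\xi_j\pm\ip$, and no two differ by $i\pi$. These solutions are continued from $e^{-2i\alpha}=0$, where all differences of roots are real. So generically no two roots differ by $2i\pi$ either.

For generic real parameters the roots are conjugation invariant. Indeed, $\bar Q(\theta)=\overline{Q(\bar\theta)}$ also solves (\ref{TQ}). The expression $[Q(\theta+\ip)\bar Q(\theta-\ip)-Q(\theta-\ip)\bar Q(\theta+\ip)]/W(\theta)$ is rational in $e^{\gamma\theta/\pi}$ and is multiplied by $e^{2i\alpha}$ under $\theta\to\theta+i\pi$, so it vanishes. In particular no root lies on $\Im v=\pm\pi$.

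For each $N$ we move the parameters to generic real values, so close to the given ones that the $A^\pm_\xi$ change by $o(1)$. The window and the expansions (\ref{expand}), (\ref{Asum}) persist, because they rest only on (\ref{ybound}) and (\ref{PJ}). Define
\[
a(\theta)=e^{-2i\alpha}\frac{W(\theta-\ip)Q(\theta+i\pi)}{W(\theta+\ip)Q(\theta-i\pi)},\qquad
a(\pm\infty)=e^{-2i(\alpha\pm\gamma S)}=e^{i\cQ_\pm},\quad|\cQ_\pm|<\pi .
\]
Let $Z^0(\theta)=-2\sum_j\arctan e^{\xi_j-\theta}$ for $|\Im\theta|<\pi$, and $Z^0=0$ in the wide strip. Let $\mu^0=\sum_k\delta_{v_k}-dZ^0/2\pi$, where the second term is a measure on the real line. Then $a=e^{iZ}$ with
\begin{equation}\label{Z}
Z=Z^0+\zeta,\qquad \zeta(\theta)=\cQ_+-\int\varphi(\theta-v)\,d\mu^0(v).
\end{equation}
For real $\theta$ this is the usual Fourier identity for the vacuum root density $1/(2\pi\cosh x)$. On crossing $\Im\theta=\pi$, the derivative of the convolution picks up a residue that cancels $(Z^0)'$, because $\cosh(\theta-i\pi)=-\cosh\theta$. At nonreal points only values modulo $2\pi$ will matter.

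Let $\mu=\sum_k\delta_{v_k}-dZ/2\pi$. The real sources and their weights are defined by
\begin{equation}\label{mu}
\mu=\mu^0-\frac{d\zeta}{2\pi}=-\frac{d\cQ}{2\pi}-\sum_hn_h\delta_h+\sum_{v\ \mathrm{complex}}\delta_v .
\end{equation}
A weight $n_h$ is positive only if $Z$ crosses an odd multiple of $\pi$ upwards at a point that is not a root. In that case $n_h=1$ and $t(h)=0$. Computing $Z(+\infty)-Z(-\infty)$ from both (\ref{Z}) and (\ref{mu}) gives the lattice counting equation of \cite{DdV97}:
\begin{equation}\label{count}
\sum n_h-M_C-2M_W=2S\Big(1-\frac\gamma\pi\Big)-\frac{\cQ_+-\cQ_-}{2\pi}.
\end{equation}

The reflection $\theta\to-\theta$, $\alpha\to-\alpha$ preserves (\ref{TQ}) and the charges of the sources. Each statement below about the right end of the real line therefore has a counterpart at the left end.

\subsection{The number of sources}

\begin{lemma}\label{sources}
At bounded height, $S$ and $\cN=\sum|n_h|+M_C+M_W$ are bounded.
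\end{lemma}

\begin{proof}
Let $\cN_0$ be the number of real zeros of $t$. By (\ref{count}),
\begin{equation}\label{N0}
S+\cN\le C(1+\cN_0).
\end{equation}
Zeros far from the centres cost almost no height, so $\cN_0$ needs a separate argument. We use Jensen's formula on the cylinder.

Let $D(x)$ be the $\mu^0$-mass of the real half-line $(x,\infty)$. From (\ref{Z}) and (\ref{mu}),
\begin{align}
\zeta(\theta)&=\cQ_++\int\varphi'(\theta-x)D(x)\,dx-\sum_{v\ \mathrm{complex}}\varphi(\theta-v),\label{zD}\\
2\pi(D+B*D)(x)&=\cQ(x)-\cQ_++\sum_{v\ \mathrm{complex}}\varphi(x-v)-2\pi\sum_{h>x}n_h .\label{D}
\end{align}
Since $\Re\varphi$ is bounded and $\|B\|_1<1$, we get $\|D\|_\infty\le C(1+\cN)$. Both $\varphi'$ and $\Im\varphi$ are integrable over the cylinder. So, for $x$ at distance at least $4$ from the centres,
\begin{equation}\label{area}
\int_{|\Re\theta-x|<3}\big|\log|a(\theta)|\big|\,d^2\theta\le CX,\qquad X=1+\cN+\rho(x).
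\end{equation}
The same piece of the cylinder contains $O(X)$ roots.

Let $J(x)$ be the mean of $\log|1+a|$ on the circle $\Re\theta=x$. By (\ref{TQ}) it equals the mean of $\log|t/W|$. So away from the $\xi_j$ it is convex and piecewise linear, and each zero of $t$ raises its slope by $2\gamma/\pi$. Also $J'(\pm\infty)=0$.

Let $x$ lie in a window, and let $Q_{loc}$ be the factor of $Q$ formed by the roots with $|\Re v-x|<3$. The function
\[
V(\theta)=\log\big|(1+a(\theta))\,Q_{loc}(\theta-i\pi)/Q_{loc}(\theta)\big|
\]
is subharmonic on $|\Re\theta-x|<3$, and its mean on the middle circle is $J(x)$. By (\ref{area}), $V\le CX$ on $|\Re\theta-x|\le2$. Conjugation invariance gives $V(x+\ip)=\log|\tau(x+\ip)|\ge-1$. Nonpositive subharmonic functions that are bounded below at one point form a bounded set in $L^1_{loc}$, and their circle means are convex. Applying this to $V/X-C$ gives $|J(x)|\le CX$.

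Now compare $J$ at $\xi\pm d$ and at $\xi\pm(d-\Lambda)$, for a fixed $\Lambda>0$. By convexity, $J'(\xi-d)$ and $-J'(\xi+d)$ are at most $C\cN/\Lambda+C_\Lambda$. Here $C_\Lambda$ may also depend on the bounds on the height and on $l$. These slopes control the number of zeros of $t$ with real part outside the windows, and all real zeros are of this kind. Thus $\cN_0\le C\cN/\Lambda+C_\Lambda$. For large $\Lambda$, this and (\ref{N0}) prove the lemma.
\end{proof}

\subsection{The sum rule}

We now prove a form of the dilogarithm trick \cite{KBP,DdV97} that holds for arbitrary sources.

A \emph{cut} is a sequence of real points $x_0$ whose distance from the centres and from the real parts of all sources tends to infinity. It is \emph{dense} if $\rho(x_0)\to\infty$. It is \emph{flat} if $\rho(x_0)\to0$ and its distance from the real roots also diverges. By Lemma \ref{sources}, every interval of diverging length on which $\rho\to\infty$ contains a dense cut. If $l\to0$, there is a flat cut with $|x_0|\le\frac12\log(1/l)$. Indeed, $D$ is bounded, so this interval contains boundedly many real roots.

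Let $\psi$ be a fixed smooth step, translated so that it rises from $0$ to $1$ on $[x_0-1,x_0+1]$. We regard it as a function of $\Re\theta$. Put
\[
\mu_\psi=\psi\mu-\frac{\psi'\cQ}{2\pi}dx,\qquad q_k=\int\psi'\cQ^kdx,\qquad I=\int Z^0d\mu_\psi .
\]
Thus $\mu_\psi$ consists of $-d(\psi\cQ)/2\pi$ and the sources to the right of the cut, and $\mu=\mu_\psi+\mu_{1-\psi}$.

Near a cut, $\zeta$ and its derivatives are bounded, by (\ref{zD}). At a dense cut we can therefore integrate by parts repeatedly against periodic functions of $Z$. For smooth $g$ of compact support and every $k$, this gives
\begin{equation}\label{osc}
\int g(x-x_0)\cQ(x)\,dx=O(\rho(x_0)^{-k}),\qquad q_1\to0,\qquad q_2\to\pi^2/3 .
\end{equation}
Then (\ref{D}) shows that $D(x_0+\cdot)$ tends weakly to a constant. At a flat cut the same is immediate from the definition of $D$. In both cases $\zeta(x_0+\cdot)$ tends locally uniformly to a constant $\zeta_0$. At a flat cut $\cQ$ also tends to a constant, so $q_2-q_1^2\to0$.

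We first express $I$ through the eigenvalue. For $0<\Im\theta<\pi$ put $u=\tau/(1+a)$ and
\[
\log u_+(\theta)=-\int\log\tanh\frac{v-\theta}2\,d\mu_\psi(v),\qquad
\log u_-(\theta)=-\int\log\tanh\frac{\theta-v}2\,d\mu_{1-\psi}(v),
\]
with the wide roots omitted. Then
\begin{equation}\label{uu}
u=\pm u_+u_- .
\end{equation}
To see this, note from (\ref{TQ}) that $u(\theta)u(\theta+i\pi)=1/a(\theta)$. The function $u'/u+\sum1/\sinh(\theta-v)$, with the sum over real and close roots, is holomorphic for $0\le\Im\theta\le\pi$ and decays at infinity. Its values at $x$ and $x+i\pi$ add up to $-iZ'(x)$. By Cauchy's formula it equals $\int dZ(x)/(2\pi\sinh(\theta-x))$. So the two sides of (\ref{uu}) have the same logarithmic derivative, and both tend to $\pm e^{-i\cQ_+/2}$ at $+\infty$.

In the same way write $\tau=\pm\tau_+\tau_-$, where $\tau_\pm$ contains the zeros and the part of the integral in (\ref{PJ}) on the side $\pm$ of $x_0$. We normalise $\tau_\pm(\mp\infty)=1$.

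\begin{lemma}\label{factor}
At a dense cut, for every $k$,
\[
\log\frac{u_\pm(\theta)}{\tau_\pm(\theta)}=O\big(\rho(x_0)^{-k}e^{-|\Re\theta-x_0|}\big)\qquad\text{for }\mp(\Re\theta-x_0)\ge2 .
\]
\end{lemma}

\begin{proof}
Move the cutoffs in $u_\pm$ and $\tau_\pm$ to $x_0\pm4$. By (\ref{osc}) and (\ref{ybound}), the error is of the stated size. The resulting functions $F_\pm=\log(u_\pm/\tau_\pm)$ are power series in $e^{\pm\theta}$ without constant term. Both are uniformly bounded on the annulus $|\Re\theta-x_0|\le2$.

On a small disc around $x_0+i\pi/4$ we have $a=O(e^{-c\rho(x_0)})$. So (\ref{uu}) gives $F_+'+F_-'=O(\rho(x_0)^{-k})$ there, for every $k$. The two-constants theorem extends this bound to the circle $\Re\theta=x_0$. Taking the positive and negative parts of the Laurent series proves the lemma.
\end{proof}

Since $a(\xi_j+\ip)=0$ and $\log\tanh\frac{v-\xi-i\pi/2}2=-2i\arctan e^{\xi-v}$, we have
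\[
e^{-iI}=\prod_ju_+(\xi_j+\ip)=\pm\prod_{\xi_j<x_0}u_+(\xi_j+\ip)\prod_{\xi_j>x_0}\frac{\tau}{u_-}(\xi_j+\ip).
\]
At a dense cut with $x_0\ge0$, Lemma \ref{factor} lets us replace $u_\pm$ by $\tau_\pm$. By Lemma \ref{window}, the sites of the rightmost centre then contribute $\pm e^{-i\cF^++o(1)}$, and the other sites contribute $1+o(1)$. At a flat cut between the centres, the factors $u_\pm$ contribute $1+O(\rho(x_0))$. In the rest of this section $\equiv$ means equality modulo $\pi$ up to $o(1)$. We have shown that
\begin{equation}\label{I}
I\equiv\cF^+\quad\text{(dense cut)},\qquad I\equiv\cF^+-\cE^+\quad\text{(flat cut)}.
\end{equation}

\begin{lemma}\label{sum}
Let $m_*$ be the total charge of the sources to the right of a dense cut $x_0\ge0$. Then
\begin{equation}\label{sumF}
\cF^+\equiv e\big(\tfrac12\cQ_++\pi m_*\big).
\end{equation}
For the light-cone chain with $l\to0$, there is also a bounded $\nu\in\frac12\ZZ$ with
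\begin{equation}\label{sumE}
\cE^+-\cF^+\equiv2(\pi-\gamma)\nu^2+\cQ_+\nu .
\end{equation}
\end{lemma}

\begin{proof}
Take a cut of either kind. Let $m_*$ be the charge and $w$ the number of wide roots to its right, and let $\nu=\int\psi\,d\mu^0$. We compute $I=\int Z\,d\mu_\psi-\int\zeta\,d\mu_\psi$.

At every source $Z$ is an odd multiple of $\pi$. Also $Z'\cQ=(\cQ^2/2)'$ and $Z(+\infty)=\cQ_+$. Integration by parts gives
\[
\int Z\,d\mu_\psi\equiv-\frac{\cQ_+^2+q_2}{4\pi},\qquad
\int\zeta\,d\mu_\psi\equiv\int\psi\zeta\,d\mu^0-\frac{\cQ_+^2-\zeta_0^2}{4\pi}-\frac{\zeta_0q_1}{2\pi}.
\]
Insert (\ref{Z}) into $\int\psi\zeta\,d\mu^0$ and split the double integral using $1=\psi(v)+(1-\psi(v))$.

The part with kernel $\psi(\theta)(1-\psi(v))\varphi(\theta-v)$ tends to zero. This kernel and its derivatives decay exponentially away from $\theta=v=x_0$, so the complex roots contribute $o(1)$. On the real line, integrate by parts in both variables and use that $D$ tends weakly to a constant.

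The other part can be symmetrised and evaluated by (\ref{refl}). This gives the first formula below, and (\ref{Z}) at the cut gives the second:
\[
\int\psi\zeta\,d\mu^0\equiv\cQ_+\nu-2\gamma\nu^2+\pi(\nu-w)^2,\qquad
\zeta_0=\cQ_+-4\gamma\nu+2\pi(\nu-w)+o(1).
\]
Computing the total mass of $\mu_\psi$ from the two expressions in (\ref{mu}) gives $\zeta_0-q_1=-2\pi(\nu+m_*+w)+o(1)$. Eliminating $\zeta_0$, we obtain
\[
I\equiv-\frac{q_2-q_1^2}{4\pi}-2(\pi-\gamma)\nu^2-(\cQ_++2\pi m_*)\nu,\qquad
4(\pi-\gamma)\nu=q_1-\cQ_+-2\pi m_*+o(1).
\]
At a dense cut, (\ref{osc}) and (\ref{I}) now give (\ref{sumF}). At a flat cut $\int\psi\,dZ^0=N\pi+o(1)$, so $\nu\in\frac12\ZZ+o(1)$, and (\ref{sumE}) follows.
\end{proof}

In particular, if $(\gamma,\alpha)$ converges, every limit point satisfies
\begin{equation}\label{sheet}
\cF^\pm=e(\alpha\pm\gamma S+\pi k_\pm)+\pi r_\pm,\qquad k_\pm,r_\pm\in\ZZ .
\end{equation}
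For fixed $k_\pm$ and $r_\pm$, we call this function of $(\gamma,\alpha)$ a \emph{sheet}. By Lemma \ref{sources}, only finitely many spins and sheets occur below a given height.

\section{UV limit and counting of the states}

\subsection{Finiteness and analyticity}

We must bound the number of states and prevent them from changing sheets at a crossing. For the first task we use the symmetry of the torus, in the spirit of the argument of Hartman, Keller and Stoica \cite{HKS}.

\begin{lemma}\label{torus}
There is an absolute constant $K_*$ with the following property. Take either chain at zero twist, with $\gamma$ and $\Theta$ fixed and all spins included. Suppose that for every even size $N'\le N$ it has at most $A$ states of height $\le K_*$. Then $\sum e^{-b\cH}\le C_b(1+A)$ at size $N$, whenever $0<b\le1$ and $N\ge4/b$.
\end{lemma}

\begin{proof}
Let $\cZ(N,N')=\mathrm{Tr}\prod_\xi\hat\tau(\xi)^{N'}$ for the chain of size $N$. For even $N'$ this equals $\sum e^{-(N'/N)\cH}$. Reading the vertex model by columns instead of rows gives $\cZ(N,N')=\cZ(N',N)$. By Lemma \ref{window}, $\cH\ge-C_1$ with $C_1$ absolute. Hence
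\begin{equation}\label{cross}
\cZ(N,N')\le e^{C_1N/N'}\cZ(N',N')\qquad\text{for even }N'\le N .
\end{equation}
Let $N_*$ maximise $\cZ(N',N')$ over even $N'\le N$, and call the maximum $\cZ_*$. If $N_*\le4$, then $\cZ_*\le C$.

Otherwise apply (\ref{cross}) to $N_*$ and an even $N'\in[N_*/3,2N_*/3]$. It shows that the states of height above $K_*$ contribute at most $e^{3C_1-K_*/3}\cZ_*$ to $\cZ_*$. Choose $K_*$ so that this is at most $\cZ_*/2$. Then $\cZ_*\le2Ae^{C_1}$. Finally use (\ref{cross}) with an even $N'\in[bN/2,bN]$.
\end{proof}

Fix $\gamma$, $S$ and, for the light-cone chain, $l$. Suppose that the number of states below each height is bounded in $N$. By Lemma \ref{lip} this property does not depend on the twist. Moreover, along a subsequence the multiset of vectors $(A^\pm_\xi)$ converges for all real $\alpha$.

\begin{lemma}\label{twist}
Such a limit is a locally finite union of graphs of real analytic functions of $\alpha\in\mathbb R$. On each graph, $(\cF^+,\cF^-)$ follows a single sheet, and this sheet has $r_\pm\ge0$.
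\end{lemma}

\begin{proof}
If there are two centres, let their sites alternate. Distribute the twist evenly over the Lax operators, which is a unitary transformation for real $\alpha$. The proof of Lemma \ref{unit} still bounds $\hat\tau$ and $\hat y$, up to a constant factor, for $|\Im\alpha|\le1$.

The operator $\hat\cK/N$ is a sum of $O(N)$ uniformly bounded terms on at most three neighbouring sites \cite{RS}. The twist enters each term through phases $e^{O(\alpha/N)}$. Hence, in norm,
\[
\hat\cK(\alpha+\varepsilon)=\hat\cK(\alpha)+\varepsilon\hat\cK'(\alpha)+O(|\varepsilon|^2)\qquad\text{for complex }|\varepsilon|\le1 .
\]
By Lemma \ref{window}, $\hat\cK\ge-C$ for every real twist. Taking $\varepsilon=\pm1$ gives $\pm\hat\cK'\le\hat\cK+C$. The perturbation is therefore relatively form bounded, with a bound $O(|\varepsilon|)$ that is uniform in $N$.

Take a contour that encloses the bottom of the spectrum of $\hat\cK(\alpha)$ and passes through a gap of the limit spectrum. The Neumann series for the resolvent shows that the spectral projection $\Pi(\varepsilon)$ is holomorphic on a disc independent of $N$, with $\Pi(\varepsilon)-\Pi(0)=O(|\varepsilon|)$. On a smaller disc, Lemma \ref{window} then gives $\|(\hat\tau(\theta)^2-1)\Pi(\varepsilon)\|\le1/2$ on the windows.

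For each eigenvalue on the range of $\Pi(\varepsilon)$, we can now apply (\ref{cauchy}) to $F=\log\tau^2$. So the $A^\pm_\xi$, defined through $\frac N2\log\tau^2$, stay bounded for complex $\varepsilon$. The symmetric polynomials of these boundedly many vectors are holomorphic and uniformly bounded. By Montel's theorem their limits are holomorphic too.

The limit multiset thus splits locally into Puiseux branches. They are real on both sides of $\varepsilon=0$, so they are analytic. Lemma \ref{lip} prevents their escape to infinity, so they extend to all real $\alpha$. Each lies in a countable union of sheets, and hence in one of them.

At the twist where the argument of $e$ in (\ref{sheet}) vanishes, Lemma \ref{window} gives $\pi r_\pm-\pi/12\ge-9/2\pi$. Hence $r_\pm\ge0$.
\end{proof}

\subsection{The homogeneous chain}

The next statement is the familiar conformal spectrum of the XXZ chain \cite{ABB}. It is only an auxiliary step here. We include a proof because we need the exact multiplicities.

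\begin{lemma}\label{hom}
Fix $0<\gamma\le\pi/2$, $\alpha$ and $S$. The multiset of pairs $(\cF^+,\cF^-)$ of the homogeneous chain converges to
\[
\Big(e(\vartheta)+2\pi|\lambda_+|,\ \ e\big(\vartheta+2(\pi-\gamma)S\big)+2\pi|\lambda_-|\Big),
\]
where $\vartheta$ runs over $\alpha+\gamma S+\pi\ZZ$ and $\lambda_\pm$ run over all partitions.
\end{lemma}

\begin{proof}
At $\gamma=\pi/2$ we use the Jordan--Wigner transformation. The states are sets of $M=N/2-S$ momenta with $e^{iNk}=(-1)^{M+1}e^{2i\alpha}$, and
\[
\cK=N\sum\cos k+N^2/\pi,\qquad \tau(\ip)=i^Ne^{i\alpha-i\sum k}.
\]
A state with bounded $\cK$ is obtained by filling an interval $(\frac\pi2+\frac{2\vartheta_-}N,\frac{3\pi}2+\frac{2\vartheta_+}N)$ and exciting each end by a partition. The ends lie midway between allowed momenta, so $\vartheta_+\in\alpha+\pi S/2+\pi\ZZ$ and $\vartheta_-=\vartheta_++\pi S$. Evaluating the two sums and using (\ref{expand}) gives $\cF^\pm\to\vartheta_\pm^2/\pi-\pi/12+2\pi|\lambda_\pm|$, as claimed.

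Next we bound the number of states. Given $\gamma$, choose $K>K_*$ that is not the height of any sheet at $(\gamma,0)$. By (\ref{sheet}), for $\gamma'$ near $\gamma$ and all large $N$, no state at zero twist has height $K$. The number of states below $K$ is therefore the same at $\gamma$ and $\gamma'$. By Lemma \ref{torus}, the property of having boundedly many states below every height is locally constant in $\gamma$. It holds at $\pi/2$, so it holds for all $\gamma$.

Call $(\gamma,\alpha)$ \emph{regular} if different sheets take different values there. For each $\gamma$, all but countably many $\alpha$ are regular. Fix a sheet. In a neighbourhood of a regular point, the number of states near this sheet is constant for large $N$, by (\ref{sheet}) and continuity of the eigenvalues. By Lemma \ref{twist}, for large $N$ it is also the same at two regular points with the same $\gamma$.

A finite cover of $[\gamma,\pi/2]$ now shows that this number equals its free fermion value. This proves the lemma at regular points. Lemma \ref{lip} extends it to all $\alpha$.
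\end{proof}

\subsection{The light-cone chain: proof of part (a)}

First let $l\to0$ at fixed $N$. Since $\mathsf L_{0j}(\theta)\to\pm e^{\pm i\gamma\sigma_0^z\sigma_j^z/2}$ as $\theta\to\pm\infty$, the chain splits into two homogeneous chains. If their spins are $S_R$ and $S_L$, their twists are $\alpha+\gamma S_L$ and $\alpha-\gamma S_R$. Every level of bounded height thus extends continuously to $l=0$. Lemmas \ref{sources} and \ref{hom} give the large $N$ spectrum there.

For the choice (\ref{choice}) this spectrum is
\begin{align*}
\cF^+&=e(\vartheta_R)+2\pi|\lambda_1|,& \cE^+&=e\big(\vartheta_R+2(\pi-\gamma)S_R\big)+2\pi|\lambda_+|,& \vartheta_R&\in\omega+\pi\ZZ,\\
\cF^-&=e(\vartheta_L)+2\pi|\lambda_2|,& \cE^-&=e\big(\vartheta_L-2(\pi-\gamma)S_L\big)+2\pi|\lambda_-|,& \vartheta_L&\in-\omega+\pi\ZZ,
\end{align*}
with $S_R+S_L=S$ and four arbitrary partitions. Since $|\omega|<\pi/2$, the condition $\cF^\pm=e(\omega)$ means that $\vartheta_R=-\vartheta_L=\omega$ and that $\lambda_1,\lambda_2$ are empty. Put $n=(S_R-S_L)/2$, which runs over $\ZZ+\sigma/2$. The arguments of $e$ in $\cE^\pm$ become $2(\pi-\gamma)n\pm\pi m/2$. By (\ref{e}), these states give exactly $\Sigma_{CFT}$.

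It remains to exchange the limits $l\to0$ and $N\to\infty$.

\begin{lemma}\label{exchange}
Fix $\gamma$, $\alpha$, $K$ and $g>0$. There are $l_1>0$ and $N_1$ with the following property. For $N\ge N_1$, if a level has height at most $K$ somewhere on $[0,l_1]$, then its vector $(\cE^\pm,\cF^\pm)$ stays within distance $g$ of that value on all of $[0,l_1]$.
\end{lemma}

\begin{proof}
Suppose not. Take counterexamples with $N\to\infty$ and $l_1\to0$ whose initial vectors converge. For each $g'\in(0,g)$, continuity gives a point of each level, with $l>0$, at distance $g'$ from its initial vector. These points have bounded height. Hence sequences of bounded height with $N\to\infty$ and $l\to0$ have uncountably many limit points. Lemma \ref{sum} and its mirror image allow only countably many.
\end{proof}

Apply Lemma \ref{exchange} at zero twist with $K=K_*$. The number of states of height $\le K_*$ is then bounded uniformly in $N$ and in $l\le l_1$. Lowering $N$ at fixed $\Theta$ lowers $l$, so Lemma \ref{torus} applies. Lemma \ref{lip} transfers its conclusion to any fixed twist. For every $b>0$ we obtain
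\begin{equation}\label{growth}
\limsup_{N\to\infty}\#\{\text{states with }\cH\le K\}\le C_be^{bK},\qquad l\le l_1 .
\end{equation}

Lemma \ref{lip} also shows that the left side is finite for every $l$. Choose a subsequence along which the spectra converge on a countable dense set of $(l,\alpha)$. By Lemma \ref{lip} they converge everywhere, and the limit is locally Lipschitz.

By Lemma \ref{twist}, at the twist (\ref{choice}) the limit values of $\cF^\pm$ have the form $e(\omega+\pi k)+\pi r$ with $r\ge0$. The smallest of these is $e(\omega)$. It is isolated, and it is attained only at $k=r=0$. So the physical part $\Sigma(l)$ is itself discrete and locally Lipschitz. Lemma \ref{exchange} gives $\Sigma(l)\to\Sigma_{CFT}$, and (\ref{growth}) justifies the limit of the character. This proves part (a).

\section{Continuum limit of the NLIE}

We now prove parts (b) and (c). Fix $l$ and a point of $\Sigma(l)$. Sources that run off to infinity would change both the constant in the NLIE and its charge, so we deal with them first.

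\subsection{Sources at infinity}

Let the twist be $\alpha=\pi m/2+\varepsilon$ with $\varepsilon$ small. Then $\cQ_\pm=-2\varepsilon\mp2\omega$, and (\ref{count}) shows that the total charge on the lattice is $m$. By Lemma \ref{twist} our point lies on an analytic graph. By the end of section 5, this graph has $\cF^\pm=e(\omega\pm\varepsilon)$.

For fixed $\varepsilon$, take eigenstates that converge to the corresponding point of the graph. At each dense cut $x_0\ge0$, (\ref{sumF}) gives
\[
e(\omega+\varepsilon-\pi m_*)-e(\omega+\varepsilon)\in\pi\ZZ .
\]
For $\varepsilon$ outside a countable set this forces $m_*=0$. There are dense cuts on both sides of $\Theta/2$. All sources between them have negative charge, because a window contains no real zeros of $t$. Hence, for large $N$, the total charge to the right of $\Theta/2$ is zero. The same is true to the left of $-\Theta/2$.

Now let $\varepsilon\to0$ through such values, slowly enough with $N$. We obtain eigenstates that converge to our point of $\Sigma(l)$ and still have zero charge beyond $\pm\Theta/2$.

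By Lemma \ref{sources} we may assume that each source either converges or has real part tending to $\pm\infty$. Let $m^\pm$ be the total charge that escapes to $\pm\infty$. A sequence $x_0\to\infty$ that grows slowly enough is a dense cut, and the charge to its right is $m^+$. Only negative charges lie between $x_0$ and $\Theta/2$, so $m^+\le0$. Likewise $m^-\le0$. By (\ref{sumF}),
\[
e(\omega-\pi m^\pm)-e(\omega)=\pi R^2m^\pm(m^\pm-m)+\pi m^\pm S\ \in\ \pi\ZZ .
\]
This is the condition in part (c). If $p$ is irrational, it forces $m^\pm\in\{0,m\}$. Since $m^\pm\le0\le m$, we get $m^\pm=0$.

\subsection{The equation and the quantisation rule}

Insert (\ref{mu}) into (\ref{Z}) and invert $1+B*$. On the real line this gives the exact lattice equation
\begin{equation}\label{latt}
Z=Z^0+C_N+\sum n_h\chi_h-\sum_{v\ \mathrm{complex}}\chi_v+G*\cQ .
\end{equation}
The constant is fixed by the limit $x\to+\infty$. Using $\cQ_+\to-2\omega$ and (\ref{choice}), we find
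\[
C_N=\Big(1-\frac{\chi_\infty}\pi\Big)\cQ_+-\chi_\infty m-\pi M_W=\pi(S-m-M_W)+o(1).
\]
Moreover $Z^0(x)+N\pi\to l\sinh x$ locally uniformly.

On a bounded piece of the cylinder there are boundedly many roots, and we may assume that they converge. Let $Q_{loc}$ be the corresponding factor of $Q$. The function $a(\theta)Q_{loc}(\theta-i\pi)/Q_{loc}(\theta+i\pi)$ is holomorphic and has no zeros there. By (\ref{area}), the logarithm of its modulus is a harmonic function bounded in $L^1$. Along a subsequence it therefore converges locally uniformly, to a limit without zeros.

So $a$ has a meromorphic limit with the required zeros and poles. The property that $(1+a(\theta))Q_{loc}(\theta-i\pi)$ is divisible by $Q_{loc}(\theta)$ passes to the limit. This is the second quantisation condition.

The limit of $a$ is not constant, because $\zeta$ is bounded on the real line. Hence $\cQ$ converges almost everywhere. We may therefore pass to the limit in (\ref{latt}) by dominated convergence, after shifting $Z$ by a multiple of $2\pi$. The identity (\ref{mu}) passes to the limit in the sense of distributions, and this is the first quantisation condition.

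The escaping sources add $\chi_\infty(m^--m^+)$ to the constant, and each escaping wide root adds a further $\pm\pi$. Let $M_W$ now count only the wide roots that remain finite. Modulo $2\pi$, the constant in the limit equation is
\[
\pi(N-S+m+M_W)+\chi_\infty(m^--m^+).
\]
Since $N-S\equiv\sigma \bmod 2$, this gives (\ref{nlie}) with the rule (\ref{rule}), modified as in part (c) when $m^\pm\ne0$.

\subsection{Energy and momentum}

Take again a slowly growing cut $x_0$. In Lemma \ref{factor} for $u_-/\tau_-$, compare the coefficients of $e^{-\theta}$. With (\ref{Asum}) and $l/2=2Ne^{-\Theta}$, this gives
\[
\cE^+=\frac l2\Big[\sum_{h<x_0}n_he^h-\sum_{v\ \mathrm{close},\ \Re v<x_0}e^v-\int\frac{dx}{2\pi}(1-\psi)e^x\cQ\Big]+o(1).
\]
Sources that escape to $-\infty$ contribute nothing in the limit. For each large fixed $x_0$, the bracket converges to the same expression for the limit solution. If $x_0$ grows slowly enough, the right side therefore tends to (\ref{energy}). The reflected argument gives $\cE^-$. This completes the proof of the theorem.

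\section{Conclusions}

For the scaling limit of the light-cone lattice in the repulsive regime, we have established the following.
\begin{enumerate}
\item The physical spectrum is discrete at every volume. Its ultraviolet limit contains each state of the $c=1$ theory exactly once, and nothing else.
\item Every level is given by a solution of the NLIE with finitely many sources, where sources at infinity are admitted for rational $p$. This answers the completeness question of \cite{FRT} in this regime.
\item The quantisation rules of \cite{FRT,FRTodd} follow from the lattice. The odd charge sectors come from the same lattice with twist $\pi/2$ modulo $\pi$.
\end{enumerate}

Some questions remain open.
\begin{enumerate}
\item We obtain the limit along subsequences. All the statements hold for every such limit, but we have not shown that the limit is unique, nor compared it with other constructions of sG theory.
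\item We have not shown that every solution of the NLIE belongs to the spectrum, or that different states give different solutions. Multiplicities in the theorem count lattice states.
\item For $p<1$ the spin-$1$ Lax operator is not unitary, so the attractive regime needs a replacement for Lemma \ref{unit}.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{YZ} V.P. Yurov and Al.B. Zamolodchikov, \emph{Int. J. Mod. Phys.} \textbf{A5} (1990) 3221.
\bibitem{TBA} Al.B. Zamolodchikov, \emph{Nucl. Phys.} \textbf{B342} (1990) 695; P. Dorey and R. Tateo, \emph{Nucl. Phys.} \textbf{B482} (1996) 639.
\bibitem{KBP} A. Kl\"umper, M.T. Batchelor and P.A. Pearce, \emph{J. Phys.} \textbf{A24} (1991) 3111.
\bibitem{DdV95} C. Destri and H.J. de Vega, \emph{Phys. Rev. Lett.} \textbf{69} (1992) 2313; \emph{Nucl. Phys.} \textbf{B438} (1995) 413.
\bibitem{DdV87} C. Destri and H.J. de Vega, \emph{Nucl. Phys.} \textbf{B290} (1987) 363.
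\bibitem{FMQR} D. Fioravanti, A. Mariottini, E. Quattrini and F. Ravanini, \emph{Phys. Lett.} \textbf{B390} (1997) 243.
\bibitem{DdV97} C. Destri and H.J. de Vega, \emph{Nucl. Phys.} \textbf{B504} (1997) 621, hep-th/9701107.
\bibitem{FRT} G. Feverati, F. Ravanini and G. Tak\'acs, \emph{Nonlinear Integral Equation and Finite Volume Spectrum of Sine-Gordon Theory}, hep-th/9805117.
\bibitem{FRTodd} G. Feverati, F. Ravanini and G. Tak\'acs, \emph{Scaling Functions in the Odd Charge Sector of Sine-Gordon/Massive Thirring Theory}, hep-th/9807160.
\bibitem{Rav} F. Ravanini, \emph{Finite Size Effects in Integrable Quantum Field Theories}, hep-th/0102148.
\bibitem{Koz} K.K. Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, arXiv:1508.05741.
\bibitem{CM} R. Conti and D. Masoero, \emph{On solutions of the Bethe Ansatz for the Quantum KdV model}, arXiv:2112.14625.
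\bibitem{MR} D. Masoero and G. Ruzza, \emph{ODE/IM Correspondence at the Free-Fermion Point}, arXiv:2605.24563.
\bibitem{DKLM} H. Duminil-Copin, K.K. Kozlowski, P. Lammers and I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.
\bibitem{KM} T.R. Klassen and E. Melzer, \emph{Int. J. Mod. Phys.} \textbf{A8} (1993) 4131.
\bibitem{RS} N.Yu. Reshetikhin and H. Saleur, \emph{Lattice regularization of massive and massless integrable field theories}, hep-th/9309135.
\bibitem{DS} C. Destri and T. Segalini, \emph{Nucl. Phys.} \textbf{B455} (1995) 759, hep-th/9506120.
\bibitem{KR} A.N. Kirillov and N.Yu. Reshetikhin, \emph{J. Phys.} \textbf{A20} (1987) 1565.
\bibitem{KP} A. Kl\"umper and P.A. Pearce, \emph{J. Stat. Phys.} \textbf{64} (1991) 13.
\bibitem{BH} J. Balog and \'A. Heged\H{u}s, \emph{TBA equations for excited states in the Sine-Gordon model}, hep-th/0304260.
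\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer (1976), chapter II.
\bibitem{TV} V. Tarasov and A. Varchenko, \emph{Bases of Bethe Vectors and Difference Equations with Regular Singular Points}, q-alg/9504011.
\bibitem{HKS} T. Hartman, C.A. Keller and B. Stoica, \emph{JHEP} \textbf{09} (2014) 118.
\bibitem{ABB} F.C. Alcaraz, M.N. Barber and M.T. Batchelor, \emph{Ann. Phys.} \textbf{182} (1988) 280.
\end{thebibliography}
\end{document}
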